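\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\code}{code}
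\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Banach's homogeneous space problem in the uniform category}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By theorems of Gowers and of Komorowski and Tomczak-Jaegermann, $\ell_2$ is the only Banach space that is isomorphic to all of its closed infinite-dimensional subspaces. We prove that this characterization fails for uniform homeomorphisms, and hence for coarse equivalences. We construct a hereditarily indecomposable Banach space whose closed infinite-dimensional subspaces are all uniformly homeomorphic to each other.
\end{abstract}

\section{Introduction}\label{s1}

The purpose of this paper is to solve the uniform version of Banach's homogeneous space problem. The linear problem gave birth to Ramsey theory without pigeonhole principle, and its answer is positive. The answer to the uniform one turns out to be negative. We first recall the linear story. All spaces are real, and a \emph{subspace} is closed and infinite-dimensional unless we say otherwise.

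\smallskip

An infinite-dimensional Banach space is \emph{hereditarily indecomposable} (HI) if it contains no topological direct sum of two subspaces. Gowers and Maurey \cite{GM} built the first such space, and showed that an HI space is isomorphic to none of its proper subspaces. Gowers \cite{Gowers} then proved a Ramsey-type theorem for block sequences and deduced the following from it.

\begin{thm}[Gowers' dichotomy]\label{dichotomy}
Every infinite-dimensional Banach space has a subspace that is HI or has an unconditional basis.
\end{thm}

Together with the work of Komorowski and Tomczak-Jaegermann \cite{KTJ}, this solved Banach's problem.

\begin{thm}[Gowers; Komorowski--Tomczak-Jaegermann]
An infinite-dimensional Banach space that is isomorphic to all of its subspaces is isomorphic to $\ell_2$.
\end{thm}

Gowers' method was made exact by Rosendal \cite{Rosendal} and turned into a general theory by de Rancourt \cite{dR}. A main use of this theory is to show that a non-Hilbertian space must have many different subspaces, see \cite{CdRF}. It is natural to ask whether these differences can be seen in the metric alone.

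\smallskip

A \emph{uniform homeomorphism} is a bijection that is uniformly continuous in both directions. Between Banach spaces, such a map is bi-Lipschitz for large distances, so it is also a coarse equivalence. It retains much of the linear structure. Ribe \cite{Ribe76} showed that it preserves the finite-dimensional subspaces up to a constant. A space uniformly homeomorphic to $\ell_p$, $1<p<\infty$, is isomorphic to $\ell_p$; this is due to Enflo for $p=2$ (see \cite{BL}) and to Johnson, Lindenstrauss and Schechtman \cite{JLS} in general. The Lipschitz version of Banach's problem was studied by Ferenczi \cite{Ferenczi}. Here is the uniform version.

\begin{question}\label{mainq}
Is every infinite-dimensional Banach space that is uniformly homeomorphic to all of its subspaces isomorphic to $\ell_2$?
\end{question}

Separable spaces that are uniformly homeomorphic without being isomorphic have been known since Ribe \cite{Ribe84}. The examples closest to this paper are those of \cite{JLS}, where the convexified Tsirelson space is shown to absorb $\ell_2$, and those of Kalton \cite{Kalton12,Kalton13}, who found such pairs among the subspaces of $c_0$ and of $\ell_p$, $1<p\neq2<\infty$. Separable Lipschitz examples have recently been announced \cite{OpenAI,Tanaka}. These results compare spaces that are chosen for the purpose. A negative answer to Question \ref{mainq} requires control of every subspace of one space.

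\smallskip

We fix some notation, with $\N=\{1,2,\ldots\}$. In a space with a finite-dimensional decomposition (FDD), $P_I$ is the projection associated with an interval $I\subseteq\N$. We write $P_t=P_{[1,t]}$ and $P_0=0$. The FDD is \emph{bimonotone} if all $P_I$ have norm at most $1$. The \emph{range} $\ran x$ of a vector is the least interval containing its support, and vectors are \emph{successive} if their ranges are. The FDD has an \emph{upper $\ell_r$-estimate} with constant $C$ if $\|\sum x_i\|\le C(\sum\|x_i\|^r)^{1/r}$ for successive vectors. Let $\K$ be the class of Banach spaces with a bimonotone FDD having an upper $\ell_2$-estimate with constant $1$. This class has a member $U$ containing a complemented copy of every other member (Proposition \ref{universal}). Our main result is the following.

\begin{thm}\label{main}
There is a Banach space $X$ with a shrinking basis, containing no unconditional basic sequence, such that every subspace of $X$ is uniformly homeomorphic to $U$.
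\end{thm}

By Theorem \ref{dichotomy}, $X$ has an HI subspace. So Question \ref{mainq} and its coarse analogue have negative answers, in a strong form.

\begin{cor}
There is an HI space that is uniformly homeomorphic to all of its subspaces, although it is isomorphic to none of the proper ones.
\end{cor}

This space is also uniformly homeomorphic to its square, because $U$ is isomorphic to its square. Since $U$ contains $c_0$, Aharoni's theorem \cite{Aharoni} shows that every separable metric space embeds uniformly and coarsely into every subspace of $X$.

\smallskip

The proof goes as follows. In section \ref{s2}, we prove a version of Pe\l czy\'nski's decomposition method for almost linear maps, whose output is an exact uniform homeomorphism. It reduces Theorem \ref{main} to showing that $U$ and an arbitrary subspace $Y\subseteq X$ are almost linear retracts of each other. In section \ref{s3}, we show that $Y$ is such a retract of $U$. The other direction takes two steps. In section \ref{s4}, we obtain $U$ as an almost linear image of spaces with an upper $\ell_r$-estimate, $r>2$, described by combinatorial data that we call \emph{patterns}. In section \ref{s5}, we use the gap between $r$ and $2$ to build $X$ so that these patterns occur in all of its subspaces. Section \ref{s6} puts the pieces together. Earlier ideas are credited where they are used.

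\section{Almost linear maps and the decomposition method}\label{s2}

In this section we prove our criterion for uniform homeomorphism. Its setting, that of homogeneous maps which are Lipschitz up to a small error, comes from Kalton \cite{Kalton12,Kalton13}.

\begin{defin}
A map $F:E\to E'$ between normed spaces is \emph{homogeneous} if $F(\lambda x)=\lambda F(x)$ for all $\lambda\in\R$. We then put $\|F\|=\sup_{x\in B_E}\|Fx\|$. Such a map is \emph{$\e$-linear} if it is uniformly continuous on $B_E$ and
\[\|F(x+y)-Fx-Fy\|\le\e(\|x\|+\|y\|)\qquad(x,y\in E).\]
\end{defin}

An $\e$-linear map extends to the completions, and satisfies
\begin{equation}\label{lip}
\|Fx-Fy\|\le(\|F\|+\e)\|x-y\|+\e\|y\|.
\end{equation}
Such maps will be obtained from the next lemma.

\begin{lem}\label{homog}
Let $G:B_E\to E'$ be uniformly continuous and bounded by $C$. Suppose that $\|G(x+y)-Gx-Gy\|\le\e$ whenever $x,y,x+y\in B_E$. Then there is a $13\e$-linear map $F$ with $\|F\|\le C$ and $\|Fx-Gx\|\le4\e$ on $B_E$.
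\end{lem}

\begin{proof}
Fix a unit vector $x$. Let $g(t)=G(tx)-tG(x)$ and $m=\sup_{[0,1]}\|g\|$. We have $\|g(t)\|\le(m+\e)/2$ for $t\le1/2$. Since $g(1)=0$, we also have $\|g(t)\|\le\|g(1-t)\|+\e$. Hence $m\le3\e$. Moreover $\|G(x)+G(-x)\|\le2\e$. So $F(tx)=t(G(x)-G(-x))/2$ is as required.
\end{proof}

\begin{thm}[Decomposition theorem]\label{decomp}
Let $Y$ and $U$ be Banach spaces, with $U$ isomorphic to $\ell_2(U)$, and let $\e_k$ decrease to $0$. Suppose that there are $\e_k$-linear maps $A_k,B'_k:U\to Y$ and $B_k,A'_k:Y\to U$, with uniformly bounded norms, such that
\[\|B'_kA'_k-1\|\le\e_k,\qquad\|B_kA_k-1\|\le\e_k,\qquad\|B_kA_l\|\le\e_{\min(k,l)}\quad(k\ne l).\]
Then $Y$ and $U$ are uniformly homeomorphic.
\end{thm}

The proof has four steps. The first is Pe\l czy\'nski's argument. The second uses Whitehead's lemma and an infinite repetition, as in Kuiper's theorem \cite{Kuiper}. The third turns approximate inverses into exact ones. The last is Ribe's way of gluing homeomorphisms of spheres \cite{Ribe84}.

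\begin{proof}
We consider families of maps indexed by the triples $k<l<m$. Call a family \emph{regular} if its members are $O(\e_k)$-linear, uniformly bounded in norm, and have a common modulus of continuity on the unit ball. Write $F\approx G$ if $\|F_{klm}-G_{klm}\|=O(\e_k)$. By \eqref{lip}, each of the four given sequences has a common modulus of continuity. So it gives a regular family, whichever of the three indices we use. Constant families of operators are regular too.

Regular families are stable under sums, compositions and finite matrices. They are also stable under $F\mapsto F^\infty$, the coordinatewise action on an $\ell_2$-sum. Indeed, having a common modulus means that for every $\eta>0$ there is $L$ such that all members satisfy $\|Fx-Fy\|\le L\|x-y\|+\eta(\|x\|+\|y\|)$. By \eqref{lip}, all these operations respect $\approx$, and we have $F(G+H)\approx FG+FH$. So the rules of matrix calculus hold modulo $\approx$.

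\smallskip

\emph{Step 1: approximate isomorphisms.} Let $V=\ell_2(U)$ and $E=U\oplus U\oplus V$; this space is isomorphic to $U$. An isomorphism $U\simeq U\oplus V$ gives inclusions $\iota_1:U\to U$ and $\iota_2:V\to U$, with projections $\pi_1,\pi_2$. Put
\[a_1=A_k\iota_1,\quad a_2=A_l\iota_1,\quad a_3=A_k\iota_2,\qquad b_1=\pi_1B_k,\quad b_2=\pi_1B_l,\quad b_3=\pi_2B_k.\]
Then $b_ia_j\approx\delta_{ij}$. So $q=1-\sum a_ib_i$ satisfies $q^2\approx q$, $qa_i\approx0$ and $b_iq\approx0$. Let $\alpha=A'_kq$, $\beta=qB'_k$ and $e=\alpha\beta$. Then $\beta\alpha\approx q$, $e^2\approx e$, $e\alpha\approx\alpha$ and $\beta e\approx\beta$.

Let $\sigma,\sigma'$ be the right and left shifts of $V$, and let $\iota,\pi$ be the inclusion of, and the projection onto, its first coordinate. Put $v=\sigma e^\infty+1-e^\infty$ and $v'=\sigma'e^\infty+1-e^\infty$. Since $e^\infty$ commutes with the shifts,
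\[v'v\approx1,\qquad vv'\approx1-\iota e\pi,\qquad v'\iota\alpha\approx0,\qquad\beta\pi v\approx0.\]
It follows that the column $\Phi_{kl}=(b_1,b_2,\iota\alpha+vb_3):Y\to E$ and the row $\Theta_{kl}=(a_1,a_2,\beta\pi+a_3v'):E\to Y$ are inverse to each other modulo $\approx$.

\smallskip

\emph{Step 2: shears.} A \emph{shear} is a family $1+N$, where $N$ is regular and $N=PN(1-P)$ for a fixed linear projection $P$ of $E$. For $s\in[0,1]$, the map $1+sN$ is a bijection with exact inverse $1-sN$. We claim that $G=\Phi_{lm}\Theta_{kl}$ is a product of finitely many shears modulo $\approx$.

If $T$ has an inverse $T'$ modulo $\approx$, then
\[w(T):=\begin{pmatrix}1&T\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-T'&1\end{pmatrix}\begin{pmatrix}1&T\\0&1\end{pmatrix}\approx\begin{pmatrix}0&T\\-T'&0\end{pmatrix},\]
so $\diag(T,T')\approx w(T)w(-1)$ is a product of six shears. Now the first entry of $\Phi_{lm}$ is the second entry of $\Phi_{kl}$, so the first row of $G$ is $(0,1,0)$ modulo $\approx$. Let $w(1)$ act on the first two summands of $E$, and write $E=U\oplus E'$. Then
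\[G\approx\begin{pmatrix}1&0\\N&1\end{pmatrix}\begin{pmatrix}1&0\\0&T\end{pmatrix}w(1)\]
for some regular $N$ and $T$. Since $G$ is invertible modulo $\approx$, so is $T$. Through an isomorphism $U\simeq\ell_2(E')$, the middle factor becomes
\[\diag(T,1,1,\ldots)\approx\diag(T,T',T,T',\ldots)\,\diag(1,T,T',T,\ldots)\]
on $\ell_2(E')$. After grouping coordinates, each factor on the right is $\diag(T^\infty,T'^\infty)$, with an extra identity block in the second case. This proves the claim.

Let $H^s=H^s_{klm}$ be the product we have found, with each shear $1+N$ replaced by $1+sN$. The maps $H^s$ are exact bijections. They and their inverses are regular, uniformly in $s\in[0,1]$. We have
\[H^0=1,\qquad(H^1)^{-1}\Phi_{lm}\approx\Phi_{kl},\qquad\Theta_{lm}H^1\approx\Theta_{kl}.\]
Changing one factor at a time shows that $s\mapsto(H^s)^{\pm1}$ is norm continuous, and that $\|(H^s)^{\pm1}-(H^{s'})^{\pm1}\|=O(|s-s'|+\e_k)$. Let $C\ge1$ be a constant that is valid in all these estimates.

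\smallskip

\emph{Step 3: exact inverses.} Choose $k_1<k_2<\ldots$ so that $\eta_n=\e_{k_n}$ has two properties. First, $C^{n+2}\eta_n\le4^{-n}$. Second, if $K$ is any composition of at most $n$ maps $(H^1_{klm})^{-1}$, then $\|Kx-Ky\|\le4^{-n}$ whenever $\|x\|,\|y\|\le C^{n+2}$ and $\|x-y\|\le C^{n+2}\eta_n$. This is possible because the modulus of continuity does not depend on the indices.

Write $\Phi_n,\Theta_n,H_n^s$ for the maps indexed by $(k_n,k_{n+1},k_{n+2})$. For $i\le n$ put
\[K_{in}=H^1_{n-1}\cdots H^1_i,\qquad\Psi_{in}=K_{in}^{-1}\Phi_n,\qquad\Xi_{in}=\Theta_nK_{in}.\]
Replacing $n$ by $n+1$ changes $\Psi_{in}$ and $\Xi_{in}$ by at most $4^{-n}$ in norm. So they converge to homogeneous maps $\Psi_i$ and $\Xi_i$ that are uniformly continuous on the ball, and lie within $2\cdot4^{-i}$ of $\Phi_i$ and $\Theta_i$. Both $\Xi_{in}\Psi_{in}=\Theta_n\Phi_n$ and $\Psi_{in}\Xi_{in}=K_{in}^{-1}\Phi_n\Theta_nK_{in}$ are within $4^{-n}$ of the identity. Therefore $\Xi_i=\Psi_i^{-1}$. Moreover $\Psi_{i+1}=H_i^1\Psi_i$.

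\smallskip

\emph{Step 4: gluing.} For $t\in[n,n+1]$ let $\Psi_t=H_n^{t-n}\Psi_n$. These bijections and their inverses are homogeneous and uniformly bounded. So $\psi_t(y)=\Psi_ty/\|\Psi_ty\|$ is a bijection from $S_Y$ onto $S_E$. The map $(t,y)\mapsto\psi_t(y)$ is uniformly continuous for bounded $t$. By \eqref{lip} and the previous estimates,
\[\|\psi_t(y)-\psi_{t'}(y')\|=O(\|y-y'\|+|t-t'|+4^{-t})\qquad(|t-t'|\le1).\]
The inverses $\psi_t^{-1}$ have the same properties. Define a bijection $h:Y\to E$ by $h(0)=0$ and $h(Ry)=R\,\psi_{\max(1,\log_2R)}(y)$ for $y\in S_Y$ and $R>0$. It is uniformly continuous on bounded sets. For $\|x\|\ge4$ and $\|x-x'\|\le1$, the last estimate gives $\|h(x)-h(x')\|=O(\|x-x'\|+1/\|x\|)$. So $h$ is uniformly continuous, and the same argument applies to $h^{-1}$.
\end{proof}

\section{Subspaces as retracts of a universal space}\label{s3}

Here we define $U$ and construct the maps $A'_k$ and $B'_k$ of Theorem \ref{decomp}. The following way of defining norms will be used several times.

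\smallskip

Let $(E_t)$ be finite-dimensional spaces, and let $S$ be a symmetric spanning subset of their algebraic direct sum. Suppose that $S$ is stable under the $P_I$ and has a bounded projection on each $E_t$. An \emph{atom} is a finite sum $\sum\lambda_is_i$, where the $s_i\in S$ are successive, $\lambda_i\ge0$ and $\sum\lambda_i^r\le1$. The \emph{$r$-hull norm} of $S$ is the gauge of the convex hull of the atoms. It is bimonotone and has an upper $\ell_r$-estimate with constant $1$. To bound a seminorm on its unit ball, it suffices to bound it on atoms. For example, take $r=2$ and let $S$ consist of the finitely supported vectors of a unit ball. We see that a space with a bimonotone FDD and an upper $\ell_2$-estimate with constant $C$ is $C$-isomorphic to a member of $\K$.

\smallskip

The first proposition is a standard variant of Pe\l czy\'nski's universal space \cite{Pel}, with Schechtman's proof \cite{Sch}.

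\begin{prop}\label{universal}
There is $U\in\K$, isomorphic to $\ell_2(U)$, such that for each $W\in\K$ there are operators $i:W\to U$ and $p:U\to W$ with $pi=1$, $\|i\|\le4$ and $\|p\|\le1$.
\end{prop}

\begin{proof}
Consider the norms on finite sums $\R^{d_1}\oplus\dots\oplus\R^{d_n}$ that are bimonotone and have an upper $\ell_2$-estimate with constant $1$. Choose a countable set $\mathcal N$ of them such that each such norm $\|\cdot\|$ satisfies $\|\cdot\|\le N\le2\|\cdot\|$ for some $N\in\mathcal N$.

Form the tree of all sequences $s=(N_1,\ldots,N_n)$ in $\mathcal N$ such that, for some $d_1,\ldots,d_n$, the norm $N_i$ is defined on $\R^{d_1}\oplus\dots\oplus\R^{d_i}$, and $N_k\le2N_i$ on that space for $i\le k$. Attach $\R^{d_n}$ to $s$, and list the nodes in an order extending the tree order. For finitely supported $x=(x_s)$, let $\|x\|=\sup_sN_n(x_{s|1},\ldots,x_{s|n})$. The completion $U_0$ belongs to $\K$.

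Given $W\in\K$, choose $N_n\in\mathcal N$ with $\|\cdot\|\le N_n\le2\|\cdot\|$ on $P_nW$. This defines a branch. The inclusion of this branch and the restriction to it are the required operators. Finally let $U=\ell_2(U_0)$, with the decompositions interleaved.
\end{proof}

A subspace of a member of $\K$ need not have the approximation property. It is nevertheless an almost linear retract of $U$.

\begin{prop}\label{sub}
Let $X$ have a bimonotone basis with an upper $\ell_2$-estimate, and let $Y\subseteq X$ be a subspace. There is $C$ such that, for every $\e\in(0,1)$, there are a $10\e$-linear map $A':Y\to U$ and an operator $B':U\to Y$, of norms at most $C$, with $B'A'=1$.
\end{prop}

\begin{proof}
The upper estimate, with constant $C_0$ say, makes the basis shrinking. So the functions $(y^{**},x^*)\mapsto y^{**}(P_n^*x^*|_Y)$ tend to $0$ pointwise on $B_{Y^{**}}\times B_{Y^\perp}$. They are uniformly bounded and continuous on this weak$^*$ compact set, so they form a weakly null sequence. By Mazur's theorem, there are finite intervals $J_1<J_2<\ldots$ and convex combinations $T_j$ of $(P_n)_{n\in J_j}$ such that $\operatorname{dist}(T_jy,Y)\le\e4^{-j}/2$ for $y\in B_Y$.

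A partition of unity on the compact set $\overline{T_j(B_Y)}$ gives a continuous map from this set to a finite-dimensional subspace of $Y$, which moves points by at most $\e4^{-j}$. Compose it with $T_j$, take the odd part on $S_Y$, and extend by homogeneity. We get a homogeneous map $h_j:Y\to Y$, uniformly continuous on the ball, with $\|h_j-T_j|_Y\|\le\e4^{-j}$. Put $h_0=T_0=0$, and let $E_j\subseteq Y$ be a nonzero finite-dimensional space containing the image of $h_j-h_{j-1}$.

The operator $T_j-T_{j-1}$ is supported on $I_j=(\min J_{j-1},\max J_j]$, where $\min J_0=0$. Note that $I_j<I_{j+2}$. Let $\mathcal W$ be the completion of the finitely supported sequences in $X$ under the norm
\[\|(x_j)\|=\max\Big(\sup_{I\text{ interval}}\Big\|\sum_{j\in I}x_j\Big\|,\ \sup_j2^j\|x_j-P_{I_j}x_j\|\Big).\]
Let $W\subseteq\mathcal W$ be the subspace given by $x_j\in E_j$. Its natural FDD is bimonotone. Let $u_1,u_2,\ldots$ be nonzero successive vectors of $W$, and for $u_i=(x_j)$ put $v_i=\sum_jP_{I_j}x_j$. Then $\|v_i\|\le2\|u_i\|$, and the $v_i$ with indices of a given parity are successive. It follows that $W$ has an upper $\ell_2$-estimate with constant $1+4C_0$.

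The operator $Ly=(T_jy-T_{j-1}y)_j$ is a contraction from $Y$ to $\mathcal W$. Let $Ay=(h_jy-h_{j-1}y)_j$. The series defining $A-L$ converges uniformly on $B_Y$, and $\|A-L\|\le5\e$. So $A:Y\to W$ is $10\e$-linear. Summation is a contraction $B:W\to Y$, and $BAy=\lim h_jy=y$.

It remains to compose with the operators given by Proposition \ref{universal}, applied to a member of $\K$ that is $(1+4C_0)$-isomorphic to $W$. We scale them so that the one from $W$ to $U$ is a contraction.
\end{proof}

\section{Patterns and a substitute for the Mazur map}\label{s4}

The Mazur map from $\ell_r$ to $\ell_2$ is almost linear when $r$ is close to $2$. The aim of this section is to find a substitute for it, with an arbitrary $W\in\K$ in place of $\ell_2$. We first describe the spaces that replace $\ell_r$. A \emph{string} is a real sequence indexed by a finite interval of $\N$. We also view it as an element of $c_{00}$.

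\begin{defin}\label{pattern}
A \emph{pattern} is a triple $\Pa=(r,L,D)$, where $r>2$, $L$ is a linear subspace of $\R^\N$, and $D$ is a symmetric set of strings, subject to the two conditions below. Here $\|\cdot\|_\Pa$ is the $r$-hull norm of $D\cup\{0\}\cup\{\pm e_t\mid t\in\N\}$ on $c_{00}$, and $\|\cdot\|^*_\Pa$ is its dual norm.
\begin{enumerate}
\item Every string in $D$ has entries in $[-1,1]$ and is the restriction of an element of $L$. Its restrictions to subintervals belong to $D$.
\item There is a constant $C_\Pa$ with the following property. For every $\gamma\in c_{00}$ and $n\in\N$, there is $\gamma'\in c_{00}$ supported after $n$ such that $\|\gamma'\|_\Pa^*\le C_\Pa\|\gamma\|_\Pa^*$ and $\langle\gamma',\ell\rangle=\langle\gamma,\ell\rangle$ for all $\ell\in L$.
\end{enumerate}
The completion of $(c_{00},\|\cdot\|_\Pa)$ is denoted by $Z_\Pa$.
\end{defin}

Note that $\|e_t\|_\Pa=\|e_t^*\|^*_\Pa=1$. Condition 2 says that whatever can be read on an element of $L$ can be read again arbitrarily late. It will be essential in Lemma \ref{lower}.

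\smallskip

For the rest of this section, fix $W\in\K$ and $\e\in(0,1)$. A finitely supported probability measure $\alpha$ on $\N$ is \emph{late} for $w\in B_W$ if $\|w-P_bw\|\le\e$ for all $b\in\supp\alpha$.

\begin{prop}\label{mazur}
There are a pattern $\Pa=(r,L,D)$, intervals $S_1<S_2<\ldots$, operators $\ell_t:W\to\R^{S_t}$, and a $200\e$-linear map $B:Z_\Pa\to W$ with $\|B\|\le12$, such that:
\begin{enumerate}
\item $\sum_{t\in I}\ell_t(w)\in D$ whenever $I$ is a finite interval, $\|P_Iw\|\le1$ and $\|w\|\le1/\e$;
\item $\|\ell_t(w)\|_\Pa\ge\e\|P_tw\|/4$;
\item $\|B(\sum_b\alpha_b\sum_{t\le b}\ell_t(w))-w\|\le15\e$ whenever $\alpha$ is late for $w\in B_W$.
\end{enumerate}
\end{prop}

We start with an estimate on multipliers, which is our source of uniform continuity.

\begin{lem}\label{mult}
Let $(x_t)$ be successive vectors in a space having an upper $\ell_2$-estimate with constant $C_0$. Suppose that $\|\sum_{t\in I}x_t\|\le1$ for all finite intervals $I$. Let $\varphi,\varphi':\N\to[0,1]$ be nonincreasing and finitely supported, with $\sup|\varphi-\varphi'|\le\delta\le1$. Then $\|\sum_t(\varphi(t)-\varphi'(t))x_t\|\le4C_0\sqrt\delta$.
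\end{lem}

\begin{proof}
We have $\varphi-\varphi'=\int_0^1(\one_{\varphi>u}-\one_{\varphi'>u})\,du$. Up to sign, the integrand is the indicator of an interval contained in $\{|\varphi-u|\le\delta\}$. These intervals are disjoint when $u$ runs through a progression of step $3\delta$. Grouping the values of $u$ into such progressions gives the bound $3\delta C_0(1+1/(3\delta))^{1/2}\le4C_0\sqrt\delta$.
\end{proof}

Let $\Z$ be the space of finitely supported sequences $z=(z_t)$ with $z_t\in P_tW$. For $w\in W$, let $Jw$ be the infinite sequence $(P_tw)_t$. A \emph{piece} is a sequence $\one_IJw$, where $I$ is a finite interval, $\|P_Iw\|\le1$ and $\|w\|\le1/\e$. Give $\Z$ the $r$-hull norm of the set of pieces. Then $\|z_t\|\le\|z\|/\e$. Atoms will be written $\sum\lambda_i\one_{I_i}Jw_i$, with successive intervals $I_i$.

This norm resembles that of James' space and those of the atomic spaces of Koch and Tataru \cite{KT}. Truncating $Jw$ at a cost $\e$ is in the spirit of a lemma of Zippin \cite{Zippin}. The estimates below use Young's method of adding points to a Riemann sum \cite{Young}.

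\begin{lem}\label{clock}
For some $r\in(2,3]$, there is a uniformly continuous map $G:B_\Z\to3B_W$ such that:
\begin{enumerate}
\item $\|G(z+z')-Gz-Gz'\|\le3\e$ whenever $z,z',z+z'\in B_\Z$;
\item $\|G(\sum_b\alpha_b\one_{[1,b]}Jw)-w\|\le3\e$ whenever $\alpha$ is late for $w\in B_W$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K=30\e^{-3}$. Let $M$ be a large integer, to be chosen, and take $r\in(2,3]$ with
\begin{equation}\label{r}
(2^{M+1}K)^{1/2-1/r}\le2.
\end{equation}
We write $C_\e$ for constants that depend on $\e$ only, and not on $M$ or $r$.

\smallskip

\emph{Clocks.} A \emph{clock} is a positive measure on $\N$ of mass at most $K$. For $f\in B_{W^*}$, define a clock by $\mu_f[1,t]=\|fP_t\|^2$. The dual form of the upper $\ell_2$-estimate gives $\|fP_I\|^2\le\mu_f(I)$ for every interval $I$.

For $z\in\Z$ and $s<t\le\infty$, put $\Delta_z(s,t)=\|z_s-P_sz_t\|$, with $z_\infty=0$. A \emph{chain} is a finite sequence of pairs $s_1<t_1\le s_2<t_2\le\ldots$. Define a measure $\nu_z$ by
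\[\nu_z[1,t]=\sup\sum_k\Delta_z(s_k,t_k)^r,\]
the supremum being over chains in $[1,t+1]$. Then $\Delta_z(s,t)^r\le\nu_z[s,t)$.

If $z$ is an atom, then $\Delta_z(s,t)=0$ when $s$ and $t$ lie in the same $I_i$. Also, at most one pair of a chain enters $I_i$, and at most one leaves it. So for an atom and a chain with points in $\sigma\cup\{\infty\}$, where $\sigma\subseteq\N$, we have
\begin{equation}\label{chain}
\Big(\sum_k\Delta_z(s_k,t_k)^r\Big)^{1/r}\le\frac2\e,\qquad\sum_k\Delta_z(s_k,t_k)\le\frac2\e\sum_{I_i\cap\sigma\ne\varnothing}\lambda_i.
\end{equation}
Thus $\nu_z[1,t]^{1/r}$ is a seminorm bounded by $2\|z\|/\e$. On $B_\Z$, the mass of $\nu_z$ is therefore at most $8\e^{-3}$, and the distribution function of $\nu_z$ is a uniformly continuous function of $z$ for the supremum norm.

\smallskip

\emph{Random Riemann sums.} Let $\theta$ be uniform in $[0,1]$. For a clock $\rho$ and $n\ge0$, let
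\[\pi_n^\rho=\{t\in\N\mid(\rho[1,t-1],\rho[1,t]]\text{ meets }\theta+2^{-n}\mathbb Z\}.\]
These sets increase with $n$, and $|\pi_n^\rho|\le2^{n+1}K$. An interval $I$ meets $\pi^\rho_n$ with probability $\min(1,2^n\rho(I))$. If it misses $\pi_n^\rho$, then $\rho(I)\le2^{-n}$ and $I$ contains at most one point of $\pi_{n+1}^\rho$.

For a finite $\pi\subseteq\N$ and $t\in\N$, let $t^-$ be the last point of $\pi\cup\{0\}$ before $t$, and $t^+$ the first point of $\pi\cup\{\infty\}$ after $t$. Put
\[S_\pi z=\sum_{t\in\pi}P_{(t^-,t]}z_t,\qquad T^\rho z=\frac1M\sum_{m=1}^M\Ex S_{\pi_m^\rho}z,\qquad Gz=T^{\nu_z}z.\]
Each $T^\rho$ is linear. The main point is that $Gz$ hardly changes when the clock is enlarged.

\begin{fact}\label{key}
Let $z\in B_\Z$ and $f\in B_{W^*}$, and let $\rho\ge\nu_z+\mu_f$ be a clock. Then
\[|f(T^\rho z)|\le2+C_\e/M\qquad\text{and}\qquad|f(Gz-T^\rho z)|\le C_\e/\sqrt M.\]
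\end{fact}

\begin{proof}
Let $r'$ be conjugate to $r$. By \eqref{r}, we have $2^{-m/2}\le2\cdot2^{-m/r'}$ for $m\le M$. Also $\sum_m2^{-m/r'}\min(1,2^{m+1}a)\le Ca^{1/r'}$ for $a\ge0$, with $C$ absolute. So H\"older's inequality gives, for every atom,
\begin{equation}\label{besov}
\sum_{m=1}^M2^{-m/2}\sum_i\lambda_i\min(1,2^{m+1}\rho(I_i))\le C_\e.
\end{equation}

The first inequality only uses $\rho\ge\mu_f$, and we may check it on an atom. Let $\pi=\pi_m^\rho$. If $I_i$ meets $\pi$, let $t_i'$ be the last point of $\pi\cup\{0\}$ before $I_i$, and $t_i''$ the last point of $\pi$ in $I_i$. The image of the atom under $S_\pi$ is
\[\sum_{I_i\cap\pi\ne\varnothing}\lambda_iP_{[\min I_i,t_i'']}w_i+\sum_{I_i\cap\pi\ne\varnothing}\lambda_iP_{(t_i',\min I_i)}w_i.\]
By the upper $\ell_2$-estimate, the first sum has norm at most $|\pi|^{1/2-1/r}\le2$. The intervals in the second sum miss $\pi$, so $f$ is at most $2^{-m/2}\lambda_i/\e$ in modulus on its $i$th term. Now take expectations and use \eqref{besov}.

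For the second inequality, fix $m\le M$. Put $\pi=\pi_m^{\nu_z}$ and $\sigma_n=\pi\cup\pi_n^\rho$ for $0\le n\le m$. Let $\omega_m$ be the supremum of $2^{-m/2}\sum_k\Delta_z(s_k,t_k)$ over chains in $\sigma_m\cup\{\infty\}$. With the clocks held fixed, this is a seminorm evaluated at $z$. An interval $I$ meets $\sigma_m$ with probability at most $\min(1,2^{m+1}\rho(I))$. So \eqref{chain} and \eqref{besov} give
\begin{equation}\label{omega}
\sum_{m=1}^M\Ex\omega_m\le C_\e.
\end{equation}

Adding a point $p$ to a finite set changes the Riemann sum by $P_{(p^-,p]}(z_p-z_{p^+})$. So it changes the value of $f$ by at most
\[\mu_f(p^-,p]^{1/2}\,\Delta_z(p,p^+).\]
If the set contains $\pi$, then $\Delta_z(p,p^+)\le2^{-m/r}\le2\cdot2^{-m/2}$. We apply this in three situations.
\begin{itemize}
\item From $\pi$ to $\sigma_0$, we add at most $2K$ points. The change is at most $C_\e2^{-m/2}$.
\item From $\sigma_{n-1}$ to $\sigma_n$, we add at most $2^{n+1}K$ points, and at most one in each gap. The pairs $(p,p^+)$ form a chain, and $\mu_f(p^-,p]\le2^{1-n}$. The change is at most $C_\e\min(2^{(n-m)/2},2^{(m-n)/2}\omega_m)$.
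\item From $\pi_m^\rho$ to $\sigma_m$, we add at most one point in each gap, because a gap has $\nu_z$-mass at most $2^{-m}$. The change is at most $\omega_m$.
\end{itemize}
In the second item, use the first bound when $2^{m-n}>M$ and the second otherwise. We get
\[|f(S_\pi z-S_{\pi_m^\rho}z)|\le C_\e(2^{-m/2}+M^{-1/2}+M^{1/2}\omega_m).\]
Averaging over $\theta$ and $m$, and using \eqref{omega}, proves the fact.
\end{proof}

Fix $M\ge1/\e$ so large that both error terms in Fact \ref{key} are at most $\e/2$. Then $\|Gz\|\le3$ on $B_\Z$. For 1, apply the fact to $z$, $z'$ and $z+z'$ with the same clock $\rho=\mu_f+\nu_z+\nu_{z'}+\nu_{z+z'}$, and use the linearity of $T^\rho$.

For 2, let $z=\sum_b\alpha_b\one_{[1,b]}Jw$ and $\rho=\mu_f+\nu_z+\alpha$. For $\pi=\pi_m^\rho$, we have $S_\pi z=\sum_b\alpha_bP_{b'}w$, where $b'=\max((\pi\cup\{0\})\cap[0,b])$. Let $b_0=\min\supp\alpha$. The $b\ge b_0$ with $b'<b_0$ form an interval missing $\pi$, so they have $\alpha$-mass at most $2^{-m}$. The other $b\ge b_0$ satisfy $\|w-P_{b'}w\|\le\e$. Hence $\|T^\rho z-w\|\le\e+1/M$, and 2 follows from Fact \ref{key}.

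\smallskip

\emph{Uniform continuity.} The operators $T^\nu$ have norm at most $2^{M+1}K/\e$. So it suffices to show that $\|T^\nu-T^{\nu'}\|$ tends to $0$, uniformly, with the supremum distance $\delta$ between the distribution functions of the clocks $\nu$ and $\nu'$.

Consider an atom, and let $\lambda>0$. Its terms with $\lambda_i\le\lambda$ contribute at most $2^{M+2}K\lambda/\e$ in total. There are at most $\lambda^{-r}$ other terms. Each is a difference of two sequences $\one_{[1,b]}Jw$ with $\|w\|\le1/\e$, and
\[T^\nu(\one_{[1,b]}Jw)=\sum_{a\le b}\varphi^\nu(a)P_{\{a\}}w,\qquad\varphi^\nu(a)=\frac1M\sum_{m=1}^M\min(1,2^m\nu[a,b]).\]
The function $\varphi^\nu$ is nonincreasing, and $|\varphi^\nu-\varphi^{\nu'}|\le2^{M+1}\delta$. We conclude by Lemma \ref{mult}, choosing first $\lambda$ and then $\delta$ small.
\end{proof}

To obtain a pattern, we replace the vector coordinates of $\Z$ by many repetitions of scalar ones.

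\begin{proof}[Proof of Proposition \ref{mazur}]
Give $P_tW$ the norm it has as the $t$th coordinate of $\Z$, and let $(u_i,\varphi_i)_{i\le d_t}$ be an Auerbach basis for it. Choose $N_t$ with $2d_t(d_tN_t)^{1-1/r}\le N_t$. Split $\N$ into consecutive intervals $S_t$ of lengths $d_tN_t$. Let $(v_s,\psi_s)_{s\in S_t}$ be $N_t$ consecutive copies of the list $(u_i/N_t,\varphi_i)_{i\le d_t}$. Define
\[\ell_t(w)=(\psi_s(P_tw))_{s\in S_t},\qquad R:c_{00}\to\Z,\quad(R\xi)_t=\sum_{s\in S_t}\xi_sv_s.\]
Then $R\ell_t(w)=\one_{\{t\}}Jw$. Let $\ell(w)\in\R^\N$ be the concatenation of the $\ell_t(w)$, and let $L=\{\ell(w)\mid w\in W\}$. Let $D$ consist of the restrictions of $\ell(w)$ to the finite intervals $S$ such that $\|w\|\le1/\e$ and $\|P_Iw\|\le1$, where $I=\{t\mid S_t\cap S\ne\varnothing\}$. Condition 1 of Definition \ref{pattern} and conclusion 1 are clear.

We claim that $\|R\xi\|\le4\|\xi\|_\Pa$. Let $\sum\lambda_i\xi_i$ be an atom of $\|\cdot\|_\Pa$. Cut each $\xi_i\in D$ into a part made of whole intervals $S_t$ and at most two \emph{fragments}, each lying in a single $S_t$. Count $\xi_i=\pm e_s$ as a fragment. The whole parts are sent to successive pieces, so they contribute at most $1$.

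A fragment with domain $S\subseteq S_t$ contains at most $|S|/d_t$ complete copies of the list and at most $2d_t$ other entries. So its image has norm at most $|S|/|S_t|+2d_t/N_t$. Let $a_t$ be the $\ell_r$-norm of the coefficients $\lambda_i$ of the fragments in $S_t$. By H\"older's inequality and the choice of $N_t$, these fragments contribute a vector of norm at most $2a_t$ in the $t$th coordinate. Since $\sum a_t^r\le2$, the total is at most $1+2\cdot2^{1/r}\le4$. This proves the claim, and conclusion 2 follows.

Now let $\gamma\in c_{00}$ and put $f(w)=\langle\gamma,\ell(w)\rangle$. Then $\|f\|\le\|\gamma\|^*_\Pa$, and $f=fP_t$ for all large $t$. For such $t$, the functional $\gamma':\xi\mapsto f((R\xi)_t)$ is supported on $S_t$, agrees with $\gamma$ on $L$, and has norm at most $4\|f\|/\e$. So $\Pa$ is a pattern.

Finally, let $F$ be obtained from $G$ by Lemma \ref{homog}. It is $39\e$-linear, has norm at most $3$, and is within $12\e$ of $G$ on $B_\Z$. The extension $B$ of $FR$ to $Z_\Pa$ is as required.
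\end{proof}

\section{Saturating a space with patterns}\label{s5}

This section is purely linear. We fix patterns $\Pa_q=(r_q,L_q,D_q)$, $q\in\N$, and build a space in which they occur everywhere. A block subspace is \emph{rational} if it is spanned by a block sequence, not necessarily normalized, with rational coordinates.

\begin{thm}\label{space}
There is a Banach space $X$, not containing $c_0$, which has a bimonotone basis with an upper $\ell_2$-estimate and satisfies the following. For every rational block subspace $Y$, there are $c>0$ and linear maps $\Lambda_q:c_{00}\to Y$ and $Q_q:X\to Z_{\Pa_q}$, $q\in\N$, such that:
\begin{enumerate}
\item $(\Lambda_qe_t)_t$ is a block sequence, and $\|\Lambda_q\xi\|\le5$ for $\xi\in D_q$;
\item $\|Q_q\|\le1$ and $Q_q\Lambda_q\xi=c\xi$ for $\xi\in c_{00}$;
\item $\|Q_q\Lambda_{q'}\xi\|\le2^{-\min(q,q')}$ for $q\ne q'$ and $\xi\in D_{q'}$.
\end{enumerate}
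\end{thm}

We use the mixed Tsirelson norms of Schlumprecht \cite{Schl} and Argyros--Deliyanni \cite{AD}, the coding of Maurey--Rosenthal \cite{MR}, and the rapidly increasing sequences of Gowers--Maurey \cite{GM}. As in the saturation under constraints of Odell--Schlumprecht \cite{OS} and Argyros--Motakis \cite{AM}, only certain functionals may be added together. Other ways of imposing quotients or dual structure on HI spaces appear in \cite{AF,AAT}. Our main constraint is that these functionals be small on the vectors that will become the $\Lambda_q\xi$.

\smallskip

Put $n_0=4$ and, for $j\ge1$,
\[m_j=n_{j-1}^4,\qquad n_j=n_{j-1}^{m_j},\qquad\delta_j=m_j^{-1/2}.\]
Then $\delta_j\le16^{-j}$, $\sum_{i\ge j}\delta_i\le2\delta_j$, $4n_j\delta_{j+1}\le1$ and $m_j=n_j^{o(1)}$.

A \emph{pair} is $p=(y,y^*)$, where $y$ and $y^*$ are nonzero elements of $c_{00}$ with rational coordinates. Its range is the least interval containing both supports. A \emph{node} is a sequence $\sigma=(q,c,p_1,\ldots,p_n)$, where $n\ge0$, $q\in\N$, $c\in(0,1]$ is rational, and the pairs have successive ranges. Nodes are ordered by extension. Fix an injection $\code$ from the nodes to the odd positive integers, increasing along extensions, such that $\code(\sigma)>q$ and, if $n\ge1$, $\code(\sigma)>\max\ran p_n$. When a node is understood, we write $j_t=\code(q,c,p_1,\ldots,p_{t-1})$.

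\begin{defin}\label{norm}
For $j\in\N$, we define the following objects on $c_{00}$. A star on a norm denotes the dual norm.
\begin{enumerate}
\item A \emph{$j$-tuple} is a sequence of at most $n_j$ nonzero successive functionals $f_l\in c_{00}$, supported in $[j,\infty)$, such that $\|f_1\|^*_{j+1}\le1$, $\|f_l\|^*_{1+\max\supp f_{l-1}}\le1$ for $l\ge2$, and
\[\sum_l|f_l(d)|\le\sqrt{m_j}\qquad\text{for all }d\in\D_{j+1}.\]
We put $|x|_j=m_j^{-1}\sup(\sum_lf_l(x)^2)^{1/2}$, the supremum being over $j$-tuples.
\item $V_j$ is the set of $y$ supported in $[j,\infty)$ with $|y|_j\le1$ and $\|y\|_{j+1}\le\delta_j$. $F_j$ is the set of $y^*\in c_{00}$ with $|y^*(x)|\le|x|_j$ for all $x$. A pair is \emph{$(j,c)$-exact} if $y\in V_j$, $y^*\in F_j$ and $y^*(y)=c$.
\item Take a node $(q,c,p_1,\ldots,p_{b-1})$ and $a\le b$ with $j_a\ge j$, such that $p_t=(y_t,y_t^*)$ is $(j_t,c)$-exact for $a\le t<b$. Take any $y_b\in V_{j_b}$, any $y_b^*\in F_{j_b}$ and any interval $I$. Take a string $\xi\in D_q$ with domain $[a,b]$, or $\gamma\in c_{00}$ with $\|\gamma\|^*_{\Pa_q}\le1$. The sets $\D_j$ and $\G_j$ consist, respectively, of all the resulting vectors and functionals
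\[d=\sum_{t=a}^b\xi_tP_Iy_t,\qquad g=\sum_{t=a}^b\gamma_tP_Iy_t^*.\]
\item $\|x\|_j=\max(\|x\|_\infty,\ \sup_{i\ge j}|x|_i,\ \sup_{g\in\G_j}|g(x)|)$.
\end{enumerate}
The space $X$ is the completion of $c_{00}$ under $\|\cdot\|=\|\cdot\|_1$.
\end{defin}

Let us explain why this recursion is legitimate. First work in $\R^{[1,N]}$. For $j>N$ there is no $j$-tuple, the sets in 2 and 3 contain no nonzero element, and $\|\cdot\|_j=\|\cdot\|_\infty$. Clauses 1--4 then define everything by descending induction on $j$. Here it matters that nothing is required of the pairs $p_t$ with $t<a$.

The same induction shows that $\|e_n\|_j=1$, that all the sets are stable under interval projections (after dropping zero entries from tuples), and that the objects defined on a larger interval restrict to those defined on $[1,N]$. In clause 3, one restricts to $[1,N]$ by stopping at the first pair whose range leaves $[1,N]$, and using its truncation as the free last term. The objects on $c_{00}$ are the unions over $N$. In particular, the basis of $X$ is bimonotone. The norms $\|\cdot\|_j$ decrease with $j$.

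\smallskip

Elements of $\D_j$ and $\G_j$ always come with a representation as in clause 3. Their summands are called \emph{terms}, and $j_t$ is the \emph{weight} of the $t$th term. Terms are successive, and a term of weight $i$ lies in $V_i$ or in $F_i$. An element of $F_i$ is regarded as a single term of weight $i$. If $i$ is a code, then $F_i\subseteq\G_i$. For $d\in\D_j$ we have $\|d\|_\infty\le\delta_j$. So $(e_n^*)$ is a $j$-tuple for all $n\ge j$.

Let $\res(g,d)$, the \emph{resonant part} of $g(d)$, be the sum of the products of a term of $g$ and a term of $d$ having the same weight.

\begin{lem}\label{res}
If $d\in\D_j$, and $g\in\G_j$ or $g\in F_i$ with $i\ge j$, then $|g(d)-\res(g,d)|\le4\delta_j$. Moreover $\|d\|\le5$.
\end{lem}

\begin{proof}
The terms of $d$ of weight greater than $i$, if any, form an element $d'$ of $\D_{i+1}$, and $|d'|_i\le\delta_i$ by clause 1. So a term of $g$ of weight $i$ is at most $\delta_i$ in modulus on $d'$. Similarly, by clause 2, the sum of the terms of $g$ of weight greater than $i$ is at most $\delta_i$ in modulus on a term of $d$ of weight $i$. Summing over $i\ge j$ gives the first assertion.

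Each product in $\res(g,d)$ has modulus at most $1$. Let $g\in\G_1$. Since the coding is injective, terms of equal weight have the same index $t$, and the two nodes then agree before their $t$th pairs. So these indices form an interval. For all of them except the last, $g$ and $d$ use the same exact pair $p_t$.

Let $I$ be the intersection of the two cutting intervals. Among these common pairs, those with range inside $I$ have indices forming an interval $S$, and they contribute $c\sum_{t\in S}\gamma_t\xi_t\in[-1,1]$. At most two other common pairs have a range meeting $I$. Hence $|\res(g,d)|\le4$, and $\|d\|\le4+4\delta_1\le5$.
\end{proof}

\begin{lem}\label{upper}
Let $x=x_1+\dots+x_n$ be a sum of successive vectors.
\begin{enumerate}
\item $\|x\|\le4(\sum\|x_k\|^2)^{1/2}$.
\item $|x|_j\le4m_j^{-1}(\sum\|x_k\|^2)^{1/2}+\sqrt2(\sum|x_k|_j^2)^{1/2}$.
\item Let $g=\sum\gamma_tg_t\in\G_1$, where $g_t=P_Iy_t^*$, and let $r$ be the exponent of its pattern. Let $O$ be the set of $t$ such that $\ran g_t$ meets at least two of the $\ran x_k$. Then $|O|\le n$ and
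\[|g(x)|\le\Big(\sum_k\|x_k\|^r\Big)^{1/r}+\Big(\sum_{t\in O}|g_t(x)|^r\Big)^{1/r}.\]
\end{enumerate}
\end{lem}

\begin{proof}
For 3, let $\Pa$ be the pattern of $g$. By duality, $\|(g_t(u))_t\|_\Pa\le\|u\|$ for all $u$. Outside $O$, the vector $(g_t(x))_t$ is a sum of successive vectors, the $k$th being an interval restriction of $(g_t(x_k))_t$. Now apply the upper $\ell_r$-estimate of $\|\cdot\|_\Pa$. Each $\ran x_k$ meets at most two of the $\ran g_t$ with $t\in O$, so $|O|\le n$.

Next, for vectors supported in a fixed $[1,N]$, we prove 2, and 1 with $\|x\|_j$ on the left, by descending induction on $j$. Let $(f_l)$ be a $j$-tuple, and let $x'$ be the sum of those $x_k$ whose range meets at most one $\ran f_l$. The induction hypothesis gives $\sum_lf_l(x')^2\le16\sum\|x_k\|^2$. Each $\ran f_l$ meets the ranges of at most two of the other $x_k$, so $\sum_lf_l(x-x')^2\le2m_j^2\sum|x_k|_j^2$. This proves 2.

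In particular $|x|_i\le2(\sum\|x_k\|^2)^{1/2}$ for all $i\ge j$. Apply this to the part of $x$ seen by each $g_t$ with $t\in O$. By 3, every $g\in\G_j$ satisfies $|g(x)|\le(1+2\sqrt2)(\sum\|x_k\|^2)^{1/2}$. This completes the induction.
\end{proof}

The next lemma is the heart of the construction. It shows that the constraint in clause 1 leaves enough tuples. Given a sequence $(x_k)$ and a finite set $A$, we write $x_A=\sum_{k\in A}x_k$.

\begin{lem}\label{lower}
Every normalized block sequence has a subsequence $(x_k)$ such that, for some $\kappa>0$,
\begin{equation}\label{low}
|x_A|_j\ge\kappa\sqrt{n_j}/m_j\qquad\text{whenever }|A|=n_j\text{ and }\min A>j.
\end{equation}
\end{lem}

\begin{proof}
We pass to subsequences without changing notation. We first find $\vartheta>0$ and $i_k\to\infty$ with $\|x_k\|_{i_k}>\vartheta$. Let $s_k=\min\supp x_k$. We may assume that $\|x_k\|_{s_k}\to0$, since otherwise we are done. If $g\in\G_1$, then after its first term that does not vanish on $x_k$, all weights exceed $s_k$. So $|g(x_k)|\le\sup_j|x_k|_j+\|x_k\|_{s_k}$. Hence, for large $k$, there is $i_k$ with $|x_k|_{i_k}>1/2$. For fixed $j$, restricting tuples to $\ran x_k$ shows that $|x_k|_j\le m_j^{-1}(1+n_j\|x_k\|_{s_k})$, which is less than $1/2$ for large $k$. So $i_k\to\infty$, as wanted.

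We may assume that $i_k>\max\supp x_{k-1}$, so that $i_k\ge k$. Choose $f_k$ supported in $\ran x_k$ with $f_k(x_k)>\vartheta$, of one of three kinds: $\pm e_n^*$; an element of $F_i$, where $i\ge i_k$ is not a code; an element of $\G_{i_k}$. We may assume that all $f_k$ are of the same kind.

\begin{fact}\label{correct}
After passing to a subsequence, there are $C\ge1$ and successive functionals $h_k$ such that:
\begin{enumerate}
\item $h_k(x_k)>\vartheta$, and $h_k(x_l)=0$ for $l\ne k$;
\item $\|h_k\|^*_{i_k}\le C$ and $i_k>\max\supp h_{k-1}$;
\item for all $j$ and $d\in\D_{j+1}$, at most two indices $k>j$ satisfy $|h_k(d)|>4C\delta_{j+1}$.
\end{enumerate}
\end{fact}

\begin{proof}
For the first two kinds take $h_k=f_k$, and use $\|d\|_\infty\le\delta_{j+1}$ or Lemma \ref{res}.

Suppose that $f_k\in\G_{i_k}$, with terms indexed by $[a_k,b_k]$. Let $\rho_k$ be the node whose code is the first weight of $f_k$. If $d$ shares a weight with $f_k$, then the node of $d$ extends $\rho_k$. We may assume that the codes of the $\rho_k$ increase. By Ramsey's theorem, we may then assume that the $\rho_k$ are pairwise incomparable or form an increasing chain. In the first case, each $d$ shares a weight with at most one $f_k$. So $h_k=f_k$ works, by Lemma \ref{res}.

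In the second case, let $(q,c,p_1,p_2,\ldots)$ be the union of the chain, with $p_t=(y_t,y_t^*)$ and weights $j_t$. Suppose that infinitely many $p_t$ fail to be $(j_t,c)$-exact. We may then assume that there is such a $t$ strictly between $b_k$ and $a_{k+1}$, for every $k$. By clause 3, no $d$ shares weights with two of the $f_k$, and again $h_k=f_k$ works.

So assume that $p_t$ is $(j_t,c)$-exact for all $t\ge a_1$. Let $\beta^k_t$ be the value on $y_t$ of the term of $f_k$ of weight $j_t$, or $0$ if there is no such term. As in the proof of Lemma \ref{res}, $\beta^k$ is $c$ times an interval restriction of the coefficient sequence of $f_k$, plus at most three coordinates of modulus at most $1$. So $\|\beta^k\|^*_{\Pa_q}\le4$.

By condition 2 of Definition \ref{pattern}, there is $\tilde\beta^k$ which is supported after $b_k$ and after $\max\supp x_k$, agrees with $\beta^k$ on $L_q$, and has dual norm at most $4C_{\Pa_q}$. Put
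\[h_k=f_k-\frac1c\sum_t\tilde\beta^k_ty_t^*,\qquad C=1+4C_{\Pa_q}/c.\]
Let $T_k$ be the least interval containing $[a_k,b_k]$ and $\supp\tilde\beta^k$. Let $R_k$ be the least interval containing $\ran x_k$ and all $\ran p_t$ with $t\in T_k$. We may assume that the $T_k$ are successive, that the $R_k$ are successive, and that $i_k>\max R_{k-1}$. Then 1 and 2 hold.

Let $d\in\D_{j+1}$ have string $\xi$ with domain $[a,b]$, and cutting interval $I$. Define $\res(h_k,d)$ by linearity. For $k>j$, Lemma \ref{res} gives $|h_k(d)-\res(h_k,d)|\le4C\delta_{j+1}$. Suppose that $k'<k<k''$, and that $\res(h_{k'},d)$ and $\res(h_{k''},d)$ are nonzero. Then the node of $d$ extends $\rho_{k''}$, the interval $[a,b]$ meets $T_{k'}$ and $T_{k''}$, and $I$ meets $R_{k'}$ and $R_{k''}$. So for every $t\in T_k$, the $t$th term of $d$ is exactly $\xi_ty_t$, and has weight $j_t$. Therefore
\[\res(h_k,d)=\langle\beta^k,\xi\rangle-\langle\tilde\beta^k,\xi\rangle=0,\]
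because $\xi$ agrees on $T_k$ with an element of $L_q$. This proves 3.
\end{proof}

Let $|A|=n_j$ and $\min A>j$. For $d\in\D_{j+1}$, we have $\|d\|\le5$, so
\[\sum_{k\in A}|h_k(d)|/C\le10+4n_j\delta_{j+1}\le\sqrt{m_j}.\]
Thus $(h_k/C)_{k\in A}$ is a $j$-tuple, and \eqref{low} holds with $\kappa=\vartheta/C$.
\end{proof}

Since $\sqrt{n_j}/m_j\to\infty$, this already shows that $X$ does not contain $c_0$. We next apply James' blocking argument \cite{James64}.

\begin{lem}\label{james}
Let $(x_k)$ be a normalized block sequence satisfying \eqref{low}. There are $\eta_j\to0$ such that, for every large $j$, there are intervals $A$ starting arbitrarily late with
\[|A|\le n_j,\qquad\|x_A\|\ge n_j^{1/2-\eta_j},\qquad|x_A|_i\le12\|x_A\|/m_i\quad(i<j).\]
\end{lem}

\begin{proof}
Put $N=n_{j-1}$, and start with any interval $A_0$ of length $n_j=N^{m_j}$ with $\min A_0>j$. Given $A_h$, split it into $N$ equal intervals. If one of them, $A'$, satisfies $\|x_{A'}\|>2\|x_{A_h}\|/\sqrt N$, call it $A_{h+1}$. Otherwise stop. As long as the process runs,
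\[2^h\kappa N^{(m_j-h)/2}/m_j\le\|x_{A_h}\|\le4N^{(m_j-h)/2}.\]
So for large $j$ it stops at some $h\le\log_2(4m_j/\kappa)=o(m_j)$, and $A=A_h$ satisfies the lower bound.

Let $(f_l)$ be an $i$-tuple with $i<j$. Let $N_l$ be the number of the $N$ parts of $x_A$ whose range meets $\ran f_l$. Then $\sum N_l\le N+n_i\le2N$. By Lemma \ref{upper}, $|f_l(x_A)|\le8\sqrt{N_l/N}\|x_A\|$. So $m_i|x_A|_i\le8\sqrt2\|x_A\|$.
\end{proof}

Call a normalized block sequence \emph{rapidly increasing} if $|x_k|_i\le12/m_i$ whenever $k\ge2$ and $i\le\max\supp x_{k-1}$. This property passes to subsequences. For such a sequence and any $i$, at most one $k$ has $|x_k|_i>12/m_i$, because $|x|_i=0$ when $i>\max\supp x$. Using Lemma \ref{upper} for the weight $j$, we get
\begin{equation}\label{ris}
|x_A|_j\le21\sqrt{n_j}/m_j\quad\text{and}\quad|x_A|_i\le2\ \ (i>j),\qquad\text{if }|A|\le n_j\text{ and }\min A>j.
\end{equation}

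We can now show that exact pairs of all weights occur in every rational block subspace. This is a strong failure of the pigeonhole principle.

\begin{prop}\label{exact}
For every rational block subspace $Y$, there is a rational $c\in(0,1]$ such that for every $j$, some $(j,c)$-exact pair $(y,y^*)$ has $y\in Y$.
\end{prop}

\begin{proof}
By Lemmas \ref{lower} and \ref{james}, $Y$ contains a rapidly increasing sequence $(x_k)$. By Lemma \ref{lower} again, we may assume that it satisfies \eqref{low}. We build from it a second rapidly increasing sequence $(u_n)$ such that, for all $i$,
\begin{equation}\label{strong}
|g(u_n)|\le24/m_i+2^{-n}\qquad\text{if }g\in\G_i\text{ has pattern }\Pa_q\text{ with }q\le\max\supp u_{n-1}.
\end{equation}

Put $u_1=x_1$. Given $u_{n-1}$, take a large even $j>\max\supp u_{n-1}$. Take $A$ as in Lemma \ref{james} with $\min A>j$, and put $u_n=x_A/\|x_A\|$. Let $g$ be as in \eqref{strong}. Its terms of weight less than $j$ contribute at most $\sum_{i'\ge i}12/m_{i'}\le24/m_i$. It has no term of weight $j$, since codes are odd. By part 3 of Lemma \ref{upper} and by \eqref{ris}, its other terms contribute at most $3n_j^{1/r_q}/\|x_A\|$. Only finitely many $q$ are involved and each $r_q$ exceeds $2$, so this is at most $2^{-n}$ when $j$ is large.

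Pass to a subsequence of $(u_n)$ satisfying \eqref{low} with some $\kappa$. Property \eqref{strong} is preserved. Now fix any $j$, and any $A$ with $|A|=n_j$ and $\min A>j$. Let $g\in\G_{j+1}$ have pattern $\Pa_q$. If $g(u_n)\ne0$, then $q<\max\supp u_n$, so \eqref{strong} applies to all later vectors. Hence $|g(u_A)|\le2+24n_j/m_{j+1}\le3$. With \eqref{ris}, this gives $\|u_A\|_{j+1}\le3$. So
\[y_0=\frac{m_j}{21\sqrt{n_j}}u_A\in V_j\qquad\text{and}\qquad|y_0|_j\ge\kappa/21.\]

Choose $y_0^*\in F_j$ with $y_0^*(y_0)>\kappa/22$. In each $\R^{[j,N]}$, the sets $V_j$ and $F_j$ are convex neighbourhoods of $0$. So we can perturb $y_0/2$ and $y_0^*/2$ to rational $y\in Y\cap V_j$ and $y^*\in F_j$ with $y^*(y)>\kappa/100$. Fix a positive rational $c\le\min(1,\kappa/100)$, and scale $y^*$ down so that $y^*(y)=c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{space}]
Only the assertion about $Y$ remains to be proved. Take $c$ as in Proposition \ref{exact}. For each $q$, choose pairs $p_t=(y_t,y_t^*)$ recursively, so that $y_t\in Y$ and $p_t$ is $(j_t,c)$-exact, where $j_t=\code(q,c,p_1,\ldots,p_{t-1})$. They are successive because $p_t$ is supported in $[j_t,\infty)$. Put
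\[\Lambda_q\xi=\sum_t\xi_ty_t,\qquad Q_qx=(y_t^*(x))_t\quad(x\in c_{00}).\]
For $\xi\in D_q$ we have $\Lambda_q\xi\in\D_q$, since all weights exceed $q$. Likewise $\sum\gamma_ty_t^*\in\G_q$ when $\gamma\in c_{00}$ and $\|\gamma\|^*_{\Pa_q}\le1$. This gives 2, and also 1 by Lemma \ref{res}. Sequences built for different values of $q$ have no weight in common. So Lemma \ref{res} gives 3 as well.
\end{proof}

\section{Uniform homeomorphisms between all subspaces}\label{s6}

We now combine the previous sections.

\begin{proof}[Proof of Theorem \ref{main}]
For each $k$, apply Proposition \ref{mazur} with $W=U$ and $\e=2^{-k}$. This gives a pattern $\Pa_k$, operators $\ell^k_t$ and a map $B^k$. Let $X$ be given by Theorem \ref{space} for these patterns. Its basis is shrinking, by the upper $\ell_2$-estimate.

Let $Y$ be a subspace of $X$. By the principle of small perturbations, the image of $Y$ under some automorphism of $X$ contains a rational block subspace. So we may assume that $Y$ contains one. Let $c$, $\Lambda_k$ and $Q_k$ be associated with it. We check the hypotheses of Theorem \ref{decomp}. The maps $A'_k$ and $B'_k$ are given by Proposition \ref{sub}.

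Fix $k$, write $\e=2^{-k}$, and let $x_t(w)=\Lambda_k\ell_t^k(w)\in Y$. These vectors are successive and depend linearly on $w\in U$. For finite intervals $I$,
\begin{equation}\label{lift}
\Big\|\sum_{t\in I}x_t(w)\Big\|\le5\max(\|P_Iw\|,\e\|w\|).
\end{equation}
Let $h$ be $0$ on $[0,\e/2]$, $1$ on $[\e,\infty)$, and affine in between. For $w\in B_U$, put $\chi_1(w)=1$ and $\chi_{t+1}(w)=h(\|w-P_tw\|)$. This sequence is nonincreasing and finitely supported, and it is a Lipschitz function of $w$ for the supremum norm. The probability measure $\alpha_b=\chi_b(w)-\chi_{b+1}(w)$ is late for $w$. Define
\[G_k(w)=\sum_t\chi_t(w)x_t(w)=\sum_b\alpha_b\sum_{t\le b}x_t(w).\]

By \eqref{lift}, $G_k$ is bounded by $5$, and $G_k(w)$ is within $5\e$ of $\sum_{t\le N}x_t(w)$ for all large $N$. The latter sum is linear in $w$. So $\|G_k(w+w')-G_k(w)-G_k(w')\|\le15\e$ whenever $w,w',w+w'\in B_U$. Next,
\[G_k(w)-G_k(w')=\sum_t\chi_t(w)x_t(w-w')+\sum_t(\chi_t(w)-\chi_t(w'))x_t(w').\]
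The first sum has norm at most $5\|w-w'\|$, and Lemma \ref{mult} applies to the second. So $G_k$ is uniformly continuous.

Let $A_k:U\to Y$ be obtained from $G_k$ by Lemma \ref{homog}, and put $B_k=c^{-1}B^kQ_k|_Y$. These maps are $O(2^{-k})$-linear and uniformly bounded. By Proposition \ref{mazur} and Theorem \ref{space}, for $w\in B_U$ and $k\ne l$,
\[\|B_kG_k(w)-w\|\le15\cdot2^{-k},\qquad\|B_kG_l(w)\|\le12c^{-1}2^{-\min(k,l)}.\]
By \eqref{lip}, replacing $G_l$ by $A_l$ in $B_kG_l$ costs $O(2^{-k}+2^{-l})$, whether or not $k=l$. So Theorem \ref{decomp} applies with $\e_k$ a constant multiple of $2^{-k}$, and $Y$ is uniformly homeomorphic to $U$.

\smallskip

Finally, fix $k$ and a unit vector $w\in P_1U$. The block sequence $(x_t(w))_t$ in $Y$ has bounded partial sums. Applying $Q_k$ and conclusion 2 of Proposition \ref{mazur} gives $\|x_t(w)\|\ge c2^{-k}/4$. So this sequence is not boundedly complete, and $Y$ is not reflexive. The space $X$ does not contain $c_0$, and it does not contain $\ell_1$ since its dual is separable. By James' theorem \cite{James50}, a space with an unconditional basis that contains neither $c_0$ nor $\ell_1$ is reflexive. So $X$ contains no unconditional basic sequence.
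\end{proof}

The failure of reflexivity is built into our method, since the sequences $Jw$ of section \ref{s4} do not tend to zero. We therefore end with the following question.

\begin{question}
Is there a reflexive infinite-dimensional Banach space, not isomorphic to $\ell_2$, that is uniformly homeomorphic to all of its subspaces?
\end{question}

\end{document}
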